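\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{theorem}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\w}{\omega}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ewt}{\operatorname{ewt}}
\newcommand{\cork}{\operatorname{cork}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Cliff}{\operatorname{Cliff}}
\newcommand{\Ob}{\operatorname{Ob}}
\def\proof{\noindent{\bf Proof.}\ \ }
\def\qed{\hfill$\square$\medskip}

\theoremstyle{change}
\theorembodyfont{\itshape}
\newtheorem{claim}{\hskip-0.2cm}[section]
\theorembodyfont{\rmfamily}
\newtheorem{subsec}[claim]{\hskip-0.2cm}

\begin{document}

\title{Special Weierstrass loci of small codimension}
\author{Claude}
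\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $S$ be a numerical semigroup of genus $g$ and weight $w$. If $g\geq 18w+26$, we show that the smooth pointed curves with Weierstrass semigroup $S$ form an irreducible locus of codimension $w$, whose closure is normal and has the class predicted by the determinantal formula. More generally, we show that the Weierstrass stratification is a transverse pullback of the Schubert stratification outside a closed subset of codimension greater than $(g-8)/18$. This bound is optimal up to a constant factor.
\end{abstract}

\section{Introduction}

Let $\M_{g,1}$ be the moduli stack of smooth pointed complex curves $(C,P)$ of genus $g\geq 2$. Write $\ell_1(P)<\dots<\ell_g(P)$ for the Weierstrass gaps at $P$. A numerical semigroup $S$ with gaps $\ell_1<\dots<\ell_g$ determines two loci:
\begin{eqnarray*}
\M_S&:=&\{(C,P)\in\M_{g,1}\,|\,\ell_i(P)=\ell_i\text{ for all }i\},\\
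W_S&:=&\{(C,P)\in\M_{g,1}\,|\,\ell_i(P)\geq\ell_i\text{ for all }i\}.
\end{eqnarray*}
They are pullbacks of a Schubert cell and of its closure. So their components have codimension at most the weight $\wt(S):=\sum(\ell_i-i)$. A component is called \emph{dimensionally proper} if equality holds.

Our main result, Theorem \ref{main}, says that these pullbacks are transverse outside a closed subset of codimension greater than $(g-8)/18$. Hence \emph{every} component of every $\M_S$ of codimension at most $(g-8)/18$ is dimensionally proper. If $g\geq 18\wt(S)+26$, our Theorem \ref{irred} adds that $\M_S$ is irreducible, that its closure is $W_S$, and that $W_S$ is normal and Cohen--Macaulay. It also gives the class of $W_S$.

The two loci of weight 2 project to the divisors of $\M_g$ studied by Diaz \cite{Di} and Cukierman \cite{Cu}. Cumino, Esteves and Gatto \cite{CEG1,CEG2} treated both divisors at once, by proving that certain special ramification schemes on the double product of a general curve are finite and reduced, and counting their points. For higher weights there are determinantal formulas for the classes, but they apply only when the codimension is the expected one; see Liou and Schwarz \cite{LS}.

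Eisenbud and Harris \cite{EH1} proved that $\M_S$ has \emph{some} dimensionally proper component if $S$ is primitive and $\wt(S)\leq g-2$, and Komeda \cite{Km} added the case of weight $g-1$. Pflueger \cite{Pf} removed the primitivity hypothesis by replacing the weight with a smaller number, the effective weight $\ewt(S)$. He asked for the number of components of $\M_S$ and their codimensions, and conjectured that, if one component has codimension less than $g$, then all have codimension $\ewt(S)$. Our Corollary \ref{pfl} proves this with ``less than $g$'' replaced by ``at most $(g-8)/18$''.

Much less was known about \emph{all} the components. Irreducibility had been proved for weight 1 \cite{EH2}, for $g\leq 6$, and for special families of semigroups; see \cite{Bu} for an account. Deligne's general lower bound for the codimension equals $\ewt(S)$ only for a short list of semigroups; see \cite{Pf}, Section 2.2. As far as we know, beyond the first few weights, neither the dimension nor the irreducibility of $\M_S$ was known for all $S$ of a given weight, however large the genus.

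Our range has the right order of magnitude, since transversality fails in codimension $\lfloor g/2\rfloor+1$; see Remark \ref{sharp}. We do not determine the best constant, and Pflueger's conjecture in its full range remains open.

As Bullock \cite{Bu} points out, degeneration methods are hard to apply to an unknown component, because it is not clear which parts of the boundary it reaches. We deal with this by topology. Proposition \ref{nonzero} shows that a subvariety $X\subset\M_{g,1}$ of codimension $c\leq(g-3)/3$ has nonzero cohomology class. By Harer stability, its closure then contains the union of a smooth curve $Y$ of genus about $3c$ and a tree of rational curves. By the Madsen--Weiss theorem, any two subvarieties of small codimension meet, and this will give irreducibility.

We have no control over $Y$, and the weight of $P$ on the limit curve may be far larger than $c$. So we keep $Y$ fixed and smooth some of the nodes. To first order, the canonical system then moves by a linear combination of bilinear forms of rank one, one for each of a collection of points of $Y\times Y$. These points can be taken general. This allows us to replace $Y$ by a line, and to estimate dimensions by sending the points to infinity one at a time.

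Several ingredients have precedents. Edidin \cite{Ed} used the low-degree homology of moduli to bound the codimension of Brill--Noether loci with $\rho\leq-3$. The class $\lambda_g\lambda_{g-1}$ that we use to detect $X$ is Faber's \cite{Fa}, and the sign of its Chern form is a case of the positivity studied by Li \cite{Li}. The dependence of limit canonical systems on the direction of smoothing was described by Esteves and Medeiros \cite{EM}. Finally, Lemma \ref{poly} is a variant of the Brill--Noether theorem for binary curves, due to Caporaso \cite{Ca} in rank at most 2 and to He \cite{He} in every rank and with ramification. We prove directly the form we need.

The article is organized as follows. Section \ref{setup} defines transversality and describes it in a chart of the Grassmannian. Section \ref{small} contains the results on arbitrary subvarieties of small codimension. Section \ref{double} studies the linear families given by general points of $Y\times Y$. Section \ref{loci} combines the two to prove the theorems.

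\section{Setup}\label{setup}

\begin{subsec}\label{jets}({\it The jet map})
We work over $\CC$, and cohomology has rational coefficients. Subvarieties are closed and irreducible. Put
$$J:=\CC[z]\,dz/(z^{2g-1}),$$
and let $F^j\subseteq J$ be the subspace of jets of order at least $j$. Let $G$ be the Grassmannian of $g$-dimensional subspaces of $J$, and $B\subset{\rm GL}(J)$ the stabilizer of the flag $F^\bullet$. The orbits of $B$ on $G$ are the Schubert cells. If $\epsilon_0<\dots<\epsilon_{g-1}$ are the orders of the nonzero elements of $E\in G$, the cell through $E$ has codimension
\begin{equation}\label{wtE}
\wt(E):=\sum_i(\epsilon_i-i)=\sum_{j=0}^{2g-1}\Big(\dim(E\cap F^j)-\max(g-j,0)\Big).
\end{equation}

Let $(C,P)$ be a stable pointed curve of genus $g$, and $z$ a local coordinate at $P$. Assume that the map $H^0(\w_C)\to J$ taking a form to its jet is injective. This is an open condition, and holds if $C$ is smooth. A family of such curves over a manifold $T$ gives, locally on $T$, a holomorphic map $\gamma\colon T\to G$, the \emph{jet map}. A change of $z$ multiplies $\gamma$ by a map $T\to B$. For smooth $C$ we have $\epsilon_{i-1}=\ell_i(P)-1$. We give $\M_S$ and $W_S$ the scheme structures pulled back from the Schubert cell and the Schubert variety.
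\end{subsec}

\begin{subsec}\label{trans}({\it Transversality})
A holomorphic map $\gamma\colon T\to G$ is \emph{transverse} at $t$ if it is transverse there to the Schubert cell through $\gamma(t)$. Equivalently, the map
$$B\times T\longrightarrow G,\qquad (b,t')\mapsto b\,\gamma(t'),$$
is a submersion at $(1,t)$. The second description shows that transversality is an open condition, also when $\gamma$ depends on parameters, and that for a jet map it does not depend on $z$. If $\gamma$ is not transverse at $t$, then neither is its composition with any map $T'\to T$, at any point over $t$.

Let $\Ob_g\subset\M_{g,1}$ be the locus where the jet map of the universal family is not transverse. It is Zariski closed, being a degeneracy locus of a map of algebraic vector bundles. Off $\Ob_g$, each $\M_S$ is smooth of codimension $\wt(S)$. Also, off $\Ob_g$, each $W_S$ is normal of codimension $\wt(S)$, because Schubert varieties are normal and invariant under $B$.
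\end{subsec}

\begin{subsec}\label{chart}({\it Charts})
Fix $E\in G$, and let $V\subset J^*$ be its annihilator. Put
$$E_j:=E\cap F^j,\qquad V_j:=V\cap(F^j)^\perp\qquad(0\leq j\leq 2g-1).$$
Then $\dim E_j-\dim V_j=g-j$. Choose a basis of $J$ that is adapted to $F^\bullet$ and contains a basis of $E$. The remaining vectors span a complement $E'$, which we identify with $V^*$. Taking graphs of maps $E\to E'$ identifies a neighborhood of $E$ in $G$ with the space $(V\otimes E)^*$ of bilinear forms on $V\times E$.

The graph of $\phi$ meets $F^j$ in a space isomorphic to the kernel of the map $E_j\to V_j^*$ induced by $\phi$. So the Schubert cells meet the chart in the sets on which all the restrictions $\phi|_{V_j\times E_j}$ have prescribed ranks. These sets are cones, and depend only on the filtered spaces $V$ and $E$. Define the corank of an $a\times b$ matrix to be $\min(a,b)$ minus its rank. Then (\ref{wtE}) becomes
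\begin{equation}\label{wtphi}
\wt(\phi)=\sum_j\cork\big(\phi|_{V_j\times E_j}\big).
\end{equation}
\end{subsec}

\begin{claim}\label{cone}{\bf Lemma.}
Let $\gamma\colon(\CC^n,0)\to((V\otimes E)^*,0)$ be a holomorphic germ, with linear part $\gamma_0$. If $\gamma$ fails to be transverse along an analytic germ $A$ through $0$, then $\gamma_0$ fails to be transverse along a cone of dimension $\dim A$.
\end{claim}

\proof The maps $\gamma_t(q):=t^{-1}\gamma(tq)$ form a holomorphic family, equal to $\gamma_0$ for $t=0$. Since the cells are cones, $\gamma_t$ is not transverse at $a/t$ for $a\in A$ and $t\neq0$. Failure of transversality is closed in $(t,q)$. So $\gamma_0$ is not transverse at any point of the tangent cone of $A$, which has dimension $\dim A$.\qed

\section{Subvarieties of small codimension}\label{small}

\begin{claim}\label{pencil}{\bf Lemma.}
Let $C$ be a smooth curve of genus $g\geq4$, and put $H:=H^0(\w_C)$. Let $N\subset H^0(\w_C^{\otimes2})$ be a subspace of dimension $c$, where $1\leq c\leq\Cliff(C)$. Then $\Pi H\cap N=0$ for a general $2$-dimensional subspace $\Pi\subset H$.
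\end{claim}

\proof Note that $2c\leq g-1$. A general $\Pi$ has no base points, so $\dim\Pi H=2g-1$ by the base-point-free pencil trick. Suppose the lemma fails. Then the variety of $(\w_1,\w_2,\alpha_1,\alpha_2)\in H^4$ such that
$$0\neq\alpha_1\w_1+\alpha_2\w_2\in N$$
has a component dominating the space of pairs $(\w_1,\w_2)$. Take a general point of that component, and put $\Pi:=\langle\w_1,\w_2\rangle$. By generic smoothness, every first-order variation of $(\w_1,\w_2)$ lifts to the component. Differentiating, we get
\begin{equation}\label{alpha}
\alpha_1H+\alpha_2H\subseteq N+\Pi H.
\end{equation}
The space on the right has dimension at most $2g-2+c$.

If both $\alpha_i$ were in $\Pi$, then $\alpha_1\w_1+\alpha_2\w_2$ would be a product of two elements of $\Pi$. But, up to scalars, a nonzero quadratic differential has only finitely many factorizations into holomorphic forms. So the factors of the nonzero elements of $N$ sweep out a subset of $\PP(H)$ of dimension at most $c-1\leq g-3$, and a general line misses it. Hence there is a $3$-dimensional space $U:=\Pi+\CC\alpha_i$, and $\dim UH\leq 2g-2+c$ by (\ref{alpha}).

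Define a bundle $\FF$ of rank 2 and determinant $\w_C$ by
$$0\to\FF^\vee\to U\otimes\OO_C\to\w_C\to0.$$
It is globally generated, and $H^0(\FF^\vee)=0$. Since $\FF\cong\FF^\vee\otimes\w_C$,
$$h^0(\FF)=3g-\dim UH\geq g+2-c.$$
The Grassmannian of planes in $H^0(\FF)$ thus has dimension at least $2(g-c)\geq g$. So it meets the projectivized kernel of $\bigwedge^2H^0(\FF)\to H$. It follows that $\FF$ has a line subbundle $A$ with $h^0(A)\geq2$. The quotient $\w_C\otimes A^{-1}$ is globally generated and nontrivial, whence $h^1(A)\geq2$. But then
$$\Cliff(C)\leq g+1-h^0(A)-h^1(A)\leq g+1-h^0(\FF)\leq c-1,$$
a contradiction.\qed

\begin{claim}\label{nonzero}{\bf Proposition.}
Let $X$ be a subvariety of $\M_g$ or of $\M_{g,1}$, of codimension $c$. If $3c\leq g-3$, then the class of $X$ in the cohomology of degree $2c$ is nonzero.
\end{claim}

\proof Let $\pi\colon\M_{g,1}\to\M_g$ be the forgetful map, and $\psi$ the first Chern class of its relative canonical bundle. If $X\subseteq\M_{g,1}$, then either $\pi_*[X]$ or $\pi_*(\psi\cdot[X])$ is a positive multiple of the class of $\pi(X)$, whose codimension is at most $c$. So we may assume that $X\subset\M_g$, and that $c\geq1$.

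Let $\ol X$ be the closure of $X$ in $\ol\M_g$, and $\lambda_k$ the Chern classes of the Hodge bundle $\EE$. Put
$$\xi:=\lambda_g\lambda_{g-1}\lambda_1^{g-2-c},$$
a class of codimension $\dim X$. The product $\lambda_g\lambda_{g-1}$ vanishes on the normalization of the boundary \cite{Fa}. By \cite{De}, Prop.~8.2.7, the class $\xi$ then vanishes in the cohomology of the boundary itself. If $[X]$ were zero, the homology class of $\ol X$ would come from the boundary, and $\int_{\ol X}\xi$ would be zero. We will show that this integral is positive.

Choose a smooth projective variety, generically finite over $\ol X$, that carries a family of stable curves degenerating along a divisor with simple normal crossings. On it, the local monodromies are unipotent and $\EE$ is the canonical extension. In this situation Chern numbers of $\EE$ are given by integrating the Chern forms of the Hodge metric over the complement of the divisor; see \cite{CKS}, Cor.~5.23, and \cite{Ko}, Thm.~5.20. So it is enough to show that the form representing $\xi$ is nonnegative on $X$, and positive at a general point.

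Let $C$ be a smooth point of $X$, and $e_1,\dots,e_g$ an orthonormal basis of $H:=H^0(\w_C)$. The cotangent space of $X$ at $C$ is $H^0(\w_C^{\otimes2})/N$, where $\dim N=c$. We view products of two elements of $H$ as cotangent vectors. By Griffiths' formula \cite{Gr}, the curvature matrix of $\EE$ at $C$ is, up to a positive constant,
$$\Theta_{ab}=\sum_k(e_ae_k)\wedge\ol{(e_be_k)}.$$
Let $\mu$ be the standard complex Gaussian measure on $H$. For each $I\subseteq\{1,\dots,g\}$,
\begin{equation}\label{wick}
\det\big(\sqrt{-1}\,\Theta_{ab}\big)_{a,b\in I}=\int_H\ \prod_{a\in I}\sqrt{-1}\,(e_a\w)\wedge\ol{(e_a\w)}\ d\mu(\w).
\end{equation}
Indeed, Wick's formula expresses the integral as a sum over the permutations of $I$, and reordering the conjugate $1$-forms produces their signs. The $k$-th Chern form is a positive multiple of the sum of (\ref{wick}) over all $I$ of size $k$. Thus the form representing $\xi$ is an average of nonnegative volume forms. It is positive at $C$ as soon as the $1$-forms occurring in one of them are a basis of the cotangent space.

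Now let $C$ be general in $X$, of gonality $k$. The $k$-gonal curves depend on at most $2g+2k-5$ moduli. So $2k\geq g+2-c\geq2c+5$, and $k\geq c+3$. By Coppens and Martens \cite{CM}, $\Cliff(C)\geq k-3\geq c$. Lemma \ref{pencil} gives a base-point-free pencil $\Pi=\langle\w_1,\w_2\rangle$ with $\Pi H\cap N=0$. Choose $b$ such that $\w_1$ has a nonzero coordinate along $e_b$. Then the products $e_a\w_1$, for all $a$, and $e_a\w_2$, for $a\neq b$, are a basis of $\Pi H$. We use them for the factors $\lambda_g$ and $\lambda_{g-1}$. By Noether's theorem the products $e_ae_{a'}$ span $H^0(\w_C^{\otimes2})$. So $g-2-c$ of them complete our $2g-1$ vectors to a basis of the cotangent space, and we use these for the factors $\lambda_1$.\qed

\begin{subsec}\label{stable}({\it Stable cohomology})
For $2\leq h<g$, let $\mathcal T_h$ be the moduli space of quadruples $(Y,P,Q,v)$, where $Y$ is a smooth curve of genus $h$, where $P$ and $Q$ are distinct points of $Y$, and $v$ is a nonzero tangent vector at $Q$. It is a classifying space for the mapping class group of a surface of genus $h$ with one marked point and one boundary circle. Gluing a fixed surface of genus $g-h$ to that circle defines a homotopy class of maps $\mathcal T_h\to\M_{g,1}$. We use two known facts.
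\begin{enumerate}
\item The induced map $H^k(\M_{g,1})\to H^k(\mathcal T_h)$ is an isomorphism for $3k\leq 2h-2$.
\item The map $\QQ[\psi,\kappa_1,\kappa_2,\dots]\to H^*(\M_{g,1})$ is an isomorphism in each degree $k$ with $3k\leq 2g-2$.
\end{enumerate}
The first is Harer's stability theorem \cite{Ha}, in the range due to Boldsen and Randal-Williams; see \cite{Wa}, Thms.~1.1 and 1.2. The second is the Madsen--Weiss theorem \cite{MW} combined with the same range. In both, one passes from a boundary circle to the marked point $P$ by the Gysin sequence; compare \cite{Lo}.
\end{subsec}

\begin{claim}\label{bezout}{\bf Corollary.}
Two subvarieties of $\M_{g,1}$ of codimensions $c_1$ and $c_2$ meet if $3(c_1+c_2)\leq g-3$.
\end{claim}

\proof By Proposition \ref{nonzero} and the second fact above, their classes are nonzero polynomials whose product is nonzero in $H^*(\M_{g,1})$. Disjoint subvarieties have zero cup product.\qed

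\begin{subsec}\label{curves}({\it The limit curves})
Write $g=h+2m-1$, with $h\geq2$ and $m\geq3$. Fix a smooth rational curve $R$ and distinct points $r_1,\dots,r_m\in R$. Let $(Y,P)$ be a smooth pointed curve of genus $h$, and $x_1,y_1,\dots,x_m,y_m$ distinct points of $Y-P$. Define
$$C(Y,P,x,y):=Y\cup R\cup R_1\cup\dots\cup R_m,$$
where $R_i$ is a smooth rational curve attached to $R$ at $r_i$, and to $Y$ at $x_i$ and $y_i$. Marked at $P$, this is a stable pointed curve of genus $g$.
\end{subsec}

\begin{claim}\label{boundary}{\bf Proposition.}
Let $X\subset\M_{g,1}$ be a subvariety of codimension $c$. If $3c+1\leq h$, then the closure $\ol X\subset\ol\M_{g,1}$ contains a curve $C(Y,P,x,y)$.
\end{claim}

\proof Since $g\geq h+5$, Proposition \ref{nonzero} applies, and $[X]\neq0$. By the first fact in Subsection \ref{stable}, there are a finite complex $K$ and a map $K\to\mathcal T_h$ such that $[X]$ has nonzero pullback to $K$.

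For the quadruples parameterized by $K$, choose continuously a holomorphic embedding of the closed unit disc in $Y-P$, centered at $Q$, whose derivative there is a positive multiple of $v$. For instance, restrict the uniformization of $Y$ to a disc of small radius, the same for all points of $K$. Let the $x_i$ and $y_i$ be the images of $2m$ fixed interior points of the disc. Plumb all the nodes of $C(Y,P,x,y)$ with a real parameter $t$, using fixed local coordinates on the disc, on $R$ and on the $R_i$. We obtain a continuous map
$$K\times[0,t_0]\longrightarrow\ol\M_{g,1}.$$
For $t>0$, the plumbed curve arises from $Y$ by replacing the disc with a fixed bordered surface of genus $g-h$. So the map on $K\times\{t\}$ is homotopic to the composition $K\to\mathcal T_h\to\M_{g,1}$. As $[X]$ has nonzero pullback, the image of $K\times\{t\}$ meets $X$. Since $K$ is compact, the image of $K\times\{0\}$ meets $\ol X$.\qed

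\section{General points of a double product}\label{double}

\begin{claim}\label{poly}{\bf Lemma.}
Let $D\geq1$. Let $\Gamma$ be a finite set of pairs $(a,b)$ of nonnegative integers, with $\min(a,b)\leq D$ and with distinct differences $a-b$. For $p=((x_i,y_i))\in(\CC^2)^n$ and $q\in\CC^n$, put
$$M_{a,b}(p,q):=\Big(\sum_{i=1}^nq_ix_i^uy_i^v\Big)_{0\leq u<a,\ 0\leq v<b},\qquad
w_\Gamma(p,q):=\sum_{(a,b)\in\Gamma}\cork M_{a,b}(p,q).$$
Then, for general $p$ and every integer $e\geq0$,
$$\dim\{q\in\CC^n\,|\,w_\Gamma(p,q)\geq e\}\leq\max(n-e,\,D-1).$$
\end{claim}

\proof We use induction on $n$, for all $\Gamma$ at once. The case $n=0$ is trivial. Pairs with $ab=0$ contribute nothing, and we discard them. The condition $w_\Gamma\geq e$ is closed, and invariant under scaling $q$. Suppose that the set it defines has a component $\mathcal Z$ dominating $(\CC^2)^n$, with general fiber of dimension $d$, where
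$$d\geq D\qquad\text{and}\qquad d>n-e.$$
Then $n\geq D$ and $e\geq1$.

For general $p$, if exactly $\min(a,b)$ of the $q_i$ are nonzero, then $M_{a,b}$ has corank zero, by the Vandermonde determinant. So $w_\Gamma$ vanishes for general $q$, and $d<n$. After renumbering, the function $q_n$ on $\mathcal Z$ is algebraic over the field generated by $p$ and $q_1,\dots,q_{n-1}$. Hence, for $p$ in a dense open set, the fiber of $\mathcal Z$ projects to a subset of $\CC^{n-1}$ of dimension at least $d$.

Choose $p$ in this open set, with $x_ny_n\neq0$. Choose it also so that the first $n-1$ points, $p'$, satisfy the lemma for each of the finitely many sets $\Gamma'$ obtained from $\Gamma$ by replacing some pairs $(a,b)$ with $(a-1,b-1)$. Fix an integer $k$ larger than all the $a$, and move the last point along the curve
$$(x,y):=(x_n/\varepsilon,\ y_n/\varepsilon^k),\qquad\varepsilon\in\CC^*.$$
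Let $\mathcal Q$ be the set of $(\varepsilon,q')\in\CC^*\times\CC^{n-1}$ such that
\begin{equation}\label{Q}
w_\Gamma\big((p',(x,y)),(q',t)\big)\geq e\quad\text{for some }t\in\CC.
\end{equation}
It is constructible and invariant under scaling $q'$, and all but finitely many of its fibers over $\CC^*$ have dimension at least $d$. So its closure in $\CC\times\CC^{n-1}$ has a component of dimension at least $d+1$ that dominates $\CC$. Being invariant under scaling, that component contains the origin. Thus the closure has a fiber $\mathcal Q_0$ of dimension at least $d$ over $\varepsilon=0$.

We claim that each $q^0\in\mathcal Q_0$ satisfies $w_{\Gamma'}(p',q^0)\geq e-1$ for one of the sets $\Gamma'$. By induction, the claim gives $d\leq\max(n-e,D-1)$, a contradiction.

To prove the claim, take a sequence of $(\varepsilon,q',t)$ satisfying (\ref{Q}), with $\varepsilon\to0$ and $q'\to q^0$. Passing to a subsequence, assume that for each $(a,b)\in\Gamma$ the corank $r_{a,b}$ of $M_{a,b}$ is constant, and that $tx^{a-1}y^{b-1}$ has a limit $\tau_{a,b}\in\CC\cup\{\infty\}$. The exponents $(a-1)+k(b-1)$ are distinct, so at most one $\tau_{a,b}$ lies in $\CC^*$. There are three cases.

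\medskip
\noindent\emph{Case 1:} $\tau_{a,b}=0$. Since $x$ and $y$ tend to infinity, $M_{a,b}$ tends to $M_{a,b}(p',q^0)$. So the latter has corank at least $r_{a,b}$.

\medskip
\noindent\emph{Case 2:} $\tau_{a,b}\in\CC^*$. The limit of $M_{a,b}$ differs from $M_{a,b}(p',q^0)$ in a single entry. So the latter has corank at least $r_{a,b}-1$.

\medskip
\noindent\emph{Case 3:} $\tau_{a,b}=\infty$. View $M_{a,b}$ as the form
$$(f,\eta)\mapsto\sum_{i<n}q'_if(x_i)\eta(y_i)+tf(x)\eta(y)$$
on polynomials with $\deg f<a$ and $\deg\eta<b$. Its left kernel has dimension $a-\min(a,b)+r_{a,b}$, and we may assume that it converges to a space $L$. Let $f^0\in L$ be the limit of elements $f$ of these kernels. Taking $\eta(z)=z^{b-1}$, we see that $tf(x)y^{b-1}$ is bounded. So $f(x)/x^{a-1}\to0$, that is, $\deg f^0<a-1$. Next, let $\deg\eta^0<b-1$, and take $\eta(z)=\eta^0(z)(1-z/y)$. This polynomial vanishes at $y$ and tends to $\eta^0$. Hence $\sum_{i<n}q^0_if^0(x_i)\eta^0(y_i)=0$. Thus $L$ lies in the left kernel of $M_{a-1,b-1}(p',q^0)$, which therefore has corank at least $r_{a,b}$.

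\medskip
Let $\Gamma'$ be obtained by lowering the pairs that fall in Case 3. As the differences $a-b$ do not change, the new pairs are distinct, and the claim follows.\qed

\begin{subsec}\label{linear}({\it Linear families})
Keep the notation of Subsection \ref{chart}. Assume that $V$ and $E$ are realized as spaces of regular functions on a smooth irreducible affine curve $Y^\circ$. Fix an integer $D\geq1$ such that
$$\min(\dim V_j,\dim E_j)\leq D\quad\text{for all }j.$$
For $p=((x_i,y_i))\in(Y^\circ\times Y^\circ)^n$, define a linear map $\phi_p\colon\CC^n\to(V\otimes E)^*$ by
\begin{equation}\label{phip}
\phi_p(q)(f,\eta):=\sum_{i=1}^nq_if(x_i)\eta(y_i).
\end{equation}
\end{subsec}

\begin{claim}\label{dim}{\bf Proposition.}
For general $p$ and every integer $e\geq0$,
$$\dim\{q\in\CC^n\,|\,\wt(\phi_p(q))\geq e\}\leq\max(n-e,\,D-1).$$
\end{claim}

\proof The sets in question are closed cones, so their dimensions are upper semicontinuous in $p$. It is enough to find one $p$ for which the bounds hold.

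Up to repetitions, the $V_j$ form a complete flag in $V$, and the $E_j$ one in $E$. Choose a point of $Y^\circ$ at which none of these linear systems ramifies, and a local coordinate $z$ centered there. Then $V$ has a basis $f_0,f_1,\dots$, whose initial segments span the $V_j$, with $f_u=z^u+O(z^{u+1})$. Choose a basis $\eta_0,\eta_1,\dots$ of $E$ in the same way. Put $\Gamma:=\{(\dim V_j,\dim E_j)\}_j$. The differences $\dim V_j-\dim E_j=j-g$ are distinct. Let $((x_i,y_i))\in(\CC^2)^n$ satisfy Lemma \ref{poly} for $\Gamma$, and let $p_\varepsilon$ consist of the points with coordinates $(\varepsilon x_i,\varepsilon y_i)$. Then
$$\varepsilon^{-u-v}\phi_{p_\varepsilon}(q)(f_u,\eta_v)$$
is holomorphic in $\varepsilon$, with value $\sum q_ix_i^uy_i^v$ at $\varepsilon=0$. Scaling rows and columns does not change coranks. By (\ref{wtphi}) and semicontinuity, $p_\varepsilon$ works for small $\varepsilon\neq0$.\qed

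\begin{claim}\label{lintrans}{\bf Proposition.}
Let $c\geq1$ and $n=2c+D$. For general $p$, the set of $q\in\CC^n$ at which $\phi_p$ is not transverse has dimension less than $n-c$.
\end{claim}

\proof The pairs $(p,q)$ at which transversality fails form a Zariski closed set, whose fibers over $p$ are cones. Suppose that the general fiber has dimension at least $n-c$. Then all the fibers do.

Write $p=(p',p'')$, where $p'$ consists of the first $c+D$ points and $p''$ of the last $c$. Fix $p'$ satisfying Proposition \ref{dim}. Let $\mathcal A$ be the set of $(p'',q')$, with $q'\in\CC^{c+D}$, such that $\phi_p$ is not transverse at $(q',0)$. Cutting each cone by $c$ hyperplanes leaves a cone of dimension at least $D$. So
\begin{equation}\label{lower}
\dim\mathcal A\geq2c+D.
\end{equation}

On the other hand, $\phi_p(q',0)=\phi_{p'}(q')$ does not depend on $p''$. Let $e$ be its weight. The conormal space of the Schubert cell at this point is an $e$-dimensional subspace of $V\otimes E$. If $(p'',q')\in\mathcal A$, it contains an element $s\neq0$ annihilating the image of $\phi_p$. Viewed as a function on $Y^\circ\times Y^\circ$, this $s$ is nonzero, and vanishes at the $c$ points of $p''$. So $e\geq1$, and the fiber of $\mathcal A$ over $q'$ has dimension at most $\min(e-1+c,\,2c)$.

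By Proposition \ref{dim}, the $q'$ of weight $e$ form a set of dimension at most $c+D-e$, or at most $D-1$. In either case, the part of $\mathcal A$ over them has dimension at most $2c+D-1$. This contradicts (\ref{lower}).\qed

\section{Special Weierstrass loci}\label{loci}

\begin{claim}\label{main}{\bf Theorem.}
Every irreducible component of $\Ob_g$ has codimension greater than $(g-8)/18$ in $\M_{g,1}$.
\end{claim}

\proof Let $X$ be a component, of codimension $c$. The jet map is transverse wherever $P$ is not a Weierstrass point, so $c\geq1$. Suppose that $g\geq18c+8$. Choose $h\in\{3c+1,3c+2\}$ with $g-h$ odd, and put
$$m:=(g-h+1)/2,\qquad D:=\lfloor(h+1)/2\rfloor,\qquad n:=2c+D.$$
Since $g\geq6c+4h$, we have
\begin{equation}\label{count}
m\geq n+c+h.
\end{equation}

\medskip
\noindent\emph{Step 1: The limit curve.}
By Proposition \ref{boundary}, $\ol X$ contains a curve $C(Y,P,x,y)$. Fix $(Y,P)$ and the isomorphism class of
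$$\LL:=\OO_Y\Big(\sum_{i=1}^m(x_i+y_i)\Big).$$
Consider all the configurations $(x,y)$ that give this class and a curve in $\ol X$. Since $\ol\M_{g,1}$ and the Jacobian of $Y$ are smooth, they form a set with a component $\Sigma$ of codimension at most $c+h$ in $Y^{2m}$. So there are $2m-c-h$ of the coordinates $x_i,y_i$ that are algebraically independent on $\Sigma$. By (\ref{count}), after renumbering, the projection
$$\Sigma\longrightarrow(Y\times Y)^n,\qquad(x,y)\mapsto p:=((x_i,y_i))_{i\leq n},$$
is dominant.

Let $C_0:=C(Y,P,x,y)$, for $(x,y)\in\Sigma$. The union of $R$ and the $R_i$ is a tree of rational curves. So restriction to $Y$ is injective on $H^0(\w_{C_0})$, and comparing dimensions we get
$$E:=H^0(\w_{C_0})=H^0(Y,\w_Y\otimes\LL).$$
As $\deg(\w_Y\otimes\LL)<2g-1$, this space injects in $J$. Thus the jet map is defined near $C_0$. In the notation of Subsection \ref{chart},
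$$E_j=H^0(Y,\w_Y\otimes\LL(-jP)),\qquad V_j=H^0(Y,\LL^{-1}(jP)).$$
In the second equality, we view a section $f$ of $\LL^{-1}(jP)$ as a function vanishing at the $x_i$ and $y_i$, and let it act on jets by $\eta\mapsto\Res_P(f\eta)$. Such a functional determines $f$, and annihilates $E$ by the residue theorem. The dimensions agree by Riemann--Roch.

The two line bundles displayed are Serre dual. So Clifford's theorem gives $\min(\dim V_j,\dim E_j)\leq D$. Trivialize $\LL$ and $\w_Y$ on an affine open set $Y^\circ\subseteq Y-P$. We are now in the situation of Subsection \ref{linear}, and the filtered spaces of functions $V$ and $E$ do not depend on $(x,y)\in\Sigma$. We may therefore choose $(x,y)\in\Sigma$ so that $p$ satisfies Proposition \ref{lintrans}.

\medskip
\noindent\emph{Step 2: A partial smoothing.}
For $i\leq n$, let $z_i$ be a local coordinate centered at $x_i$. For small $q\in\CC^n$, let $x_i(q)$ be the point where $z_i=q_i$. We define a curve $C_q$ by modifying $C_0$ at each index $i$ with $q_i\neq0$: remove $R_i$, attach $R$ to $Y$ by gluing $r_i$ to $x_i$, and glue $x_i(q)$ to $y_i$. When $x_i(q)$ collides with $x_i$, stable reduction restores $R_i$. So the $C_q$ form a holomorphic family of stable pointed curves over a polydisc.

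Let $\gamma$ be its jet map, written in the chart $(V\otimes E)^*$, so that $\gamma(0)=0$. The jet map of a Kuranishi family of $C_0$ fails to be transverse along $X$, hence along $\ol X$. By Subsection \ref{trans}, $\gamma$ fails to be transverse along the preimage of $\ol X$ in the polydisc. This preimage contains $0$, and has dimension at least $n-c$ there. By Lemma \ref{cone}, the linear part $\gamma_0$ fails to be transverse along a cone of dimension at least $n-c$.

\medskip
\noindent\emph{Step 3: The linear part.}
For $\eta\in E$, let $\eta_q$ be the section of $\w_{C_q}$ whose jet is the point over $\eta$ in the graph of $\gamma(q)$. It depends holomorphically on $q$, and $\eta_0=\eta$. For $f\in V$,
$$\gamma(q)(f,\eta)=\Res_P(f\eta_q).$$
On $Y$, the form $\eta_q$ has at most simple poles, at the points $x_i$, $y_i$ and $x_i(q)$. The function $f$ vanishes at the $x_i$ and $y_i$. If $q_i\neq0$, the residues of $\eta_q$ at $x_i(q)$ and $y_i$ are opposite. So the residue theorem on $Y$ gives
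$$\gamma(q)(f,\eta)=\sum_{i=1}^nf(x_i(q))\,\Res_{y_i}\eta_q,$$
the terms with $q_i=0$ being zero. Hence
$$\gamma_0(q)(f,\eta)=\sum_{i=1}^nq_i\,\frac{df}{dz_i}(x_i)\,\Res_{y_i}\eta.$$
Up to nonzero constants independent of $f$ and $\eta$, the last two factors are the value at $x_i$ of $f$ as a section of $\LL^{-1}$, and the value at $y_i$ of $\eta$ as a section of $\w_Y\otimes\LL$. So, after rescaling the $q_i$, the map $\gamma_0$ is the map $\phi_p$ of (\ref{phip}). The conclusion of Step 2 now contradicts Proposition \ref{lintrans}.\qed

\begin{claim}\label{pfl}{\bf Corollary.}
If $\M_S$ has a component of codimension $c\leq(g-8)/18$, then $c=\wt(S)=\ewt(S)$, and every component of $\M_S$ is generically reduced of codimension $c$.
\end{claim}

\proof By Theorem \ref{main}, the given component is not contained in $\Ob_g$, so $c=\wt(S)$. Every component has codimension at most $\wt(S)$. Hence none is contained in $\Ob_g$, and all are generically smooth of codimension $c$. Finally, $c\leq\ewt(S)\leq\wt(S)$ by \cite{Pf}, Thm.~1.2.\qed

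\begin{claim}\label{irred}{\bf Theorem.}
Let $S$ be a numerical semigroup of genus $g$ and weight $w$, with $g\geq18w+26$. Then $W_S$ is irreducible, normal and Cohen--Macaulay, of codimension $w$ in $\M_{g,1}$, and $\M_S$ is a dense open subset of it. Furthermore, put $\alpha_i:=\ell_{g+1-i}-(g+1-i)$ for $i=1,\dots,g$, and let $c^{(i)}_k$ be the part of degree $k$ of
$$\big(1-\lambda_1+\lambda_2-\dots+(-1)^g\lambda_g\big)\prod_{u=1}^{g-i+\alpha_i}(1+u\psi).$$
Then, in the rational Chow ring of $\M_{g,1}$,
\begin{equation}\label{class}
\big[\,\ol{\M_S}\,\big]=[W_S]=\det\Big(c^{(i)}_{\alpha_i+j-i}\Big)_{1\leq i,j\leq g}.
\end{equation}
\end{claim}

\proof If $\ell$ is a gap of $S$ and $0\leq a\leq\ell$, then $a$ or $\ell-a$ is a gap. Hence $\ell_i\leq2i-1$ for all $i$. So $W_S$ contains the Weierstrass points of hyperelliptic curves, and is not empty.

By Theorem \ref{main}, $\Ob_g$ has codimension at least $w+2$. Every component of $W_S$ has codimension at most $w$, and so meets the complement of $\Ob_g$. It follows from Subsection \ref{trans} that $W_S$ has pure codimension $w$. Off $\Ob_g$, the set $W_S-\M_S$ is a finite union of strata of codimension at least $w+1$. So $\M_S$ is dense in $W_S$.

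Now, $W_S$ is the locus where, for each $i$, the map from $\EE$ to the bundle of jets of the canonical bundle modulo order $g-i+\alpha_i$ has a kernel of dimension at least $i$. That bundle has Chern roots $\psi,2\psi,\dots,(g-i+\alpha_i)\psi$. Also, $c(\EE)^{-1}=c(\EE^\vee)$ by Mumford's relation. Since the codimension is the expected one, the Kempf--Laksov theorem (\cite{Fu}, Thm.~14.3) shows that $W_S$ is Cohen--Macaulay and that its class is the determinant in (\ref{class}).

The scheme $W_S$ is normal off $\Ob_g$, which meets it in codimension at least 2. By Serre's criterion, $W_S$ is normal, and in particular reduced. Its irreducible components are therefore disjoint. But $6w\leq g-3$, so any two of them meet by Corollary \ref{bezout}. Thus there is only one.\qed

\begin{claim}\label{weight}{\bf Corollary.}
Let $w\geq1$ and $g\geq18w+26$. The locus in $\M_{g,1}$ of Weierstrass points of weight at least $w$ has exactly one irreducible component for each partition of $w$, and each has codimension $w$. Its image in $\M_g$ has pure codimension $w-1$.
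\end{claim}

\proof Let $\alpha$ be a partition of $w$, with $r$ nonzero parts, and put $\ell_{g+1-i}:=g+1-i+\alpha_i$. The largest $\ell_i$ is $g+\alpha_1$, and the least positive integer not among the $\ell_i$ is $g+1-r$. Since $\alpha_1+2r\leq2w+1\leq g+1$, twice the second number exceeds the first. So the $\ell_i$ are the gaps of a semigroup. Every partition of size at least $w$ contains one of size $w$. Thus our locus is the union of the $W_S$ of weight $w$, and Theorem \ref{irred} applies. A curve has finitely many Weierstrass points, which gives the last statement.\qed

\begin{subsec}\label{sharp}{\bf Remark.}
The bound of Theorem \ref{main} cannot be raised to $\lfloor g/2\rfloor+1$. Indeed, let $g\geq3$ and $k:=\lfloor(g+1)/2\rfloor$. The locus where $h^0(\OO_C(kP))\geq2$ is nonempty, and is the pullback of a Schubert variety of codimension $g+1-k=\lfloor g/2\rfloor+1$. At each of its points, the first two positive nongaps are at most $k$ and $2k$. So the weight is at least
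$$(g+1-k)+(g+2-2k)>g+1-k.$$
Each component of this locus thus has codimension less than the weight of its general point, and lies in $\Ob_g$. Hence the codimension of $\Ob_g$ lies between $(g-8)/18$ and $g/2+1$.
\end{subsec}

\end{document}
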